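# Every non-shear convex hydrostatic flow breaks down in finite time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cañulef-Aguilar proved that, under a sign condition on the data, a solution of the hydrostatic Euler equations with $u_{yy}>0$ either becomes singular or loses this Rayleigh condition in finite time. We remove the sign condition. Every non-shear solution breaks down, and its lifespan obeys an explicit bound that is optimal up to the square root of a logarithm. For monotone profiles with constant vorticity on each wall we also decide the alternative: the Rayleigh condition always collapses, and no singularity can come first.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$ and $D=\mathbb T\times[0,1]$. The hydrostatic Euler equations are
$$u_t+uu_x+wu_y+P_x=0,\qquad u_x+w_y=0,\qquad P_y=0,\qquad w|_{y=0,1}=0. \tag{1.1}$$
The vorticity $\omega=u_y$ is transported by $(u,w)$, and $\int_Du^2$ is conserved. The flux $\int_0^1u\,dy$ is constant, and we make it zero by a Galilean transformation. A bar denotes the average in $x$, and we normalize $\bar P=0$. A flow is a *shear flow* if $u=\bar u$.

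A *Rayleigh solution* on $[0,T]$ is a solution with $u,w,P,\omega\in C^1(D\times[0,T])$ and $\omega_y>0$ on $D\times[0,T]$. Put
$$M=\|\omega_0\|_{L^\infty},\qquad \varepsilon=\|u_0-\bar u_0\|_{L^2(D)}.$$
Then $|\omega|\le M$, $|u|\le M/2$ and $\varepsilon\le M/2$.

### Previous results

Brenier [4] proved local solvability when $\partial_y\omega_0>0$ and $\omega_0$ is constant on each wall. He also showed that such solutions are generally not global, by finding an identity that global solutions must satisfy (see Remark 2.2).

Masmoudi and Wong [11] removed the wall condition. For $\omega_0\in H^4(D)$ with $\min\partial_y\omega_0>0$ they obtained a unique Rayleigh solution $\omega\in C_tH^4\cap C^1_tH^3$, on a time interval controlled by $\|\omega_0\|_{H^4}$ and $\min\partial_y\omega_0$. Let $T_*$ be its maximal forward lifespan. If $T_*<\infty$, then
$$\limsup_{t\uparrow T_*}\|\omega\|_{H^4}=\infty\qquad\text{or}\qquad \limsup_{t\uparrow T_*}\|1/\omega_y\|_{L^\infty}=\infty. \tag{1.2}$$

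The best breakdown result known to us in this class is due to Cañulef-Aguilar [5, Theorem 1]. Let
$$E_1=\int_D\frac{\omega\omega_x}{\omega_y},\qquad E_2=\int_Du^2\,\frac{\omega\omega_x}{\omega_y}.$$
He proved that $T_*<\infty$ for non-shear data with $E_1(0)\ge0$ or $E_2(0)\ge0$. When the corresponding inequality is strict, he obtained $T_*\le1/E_1(0)$ or $T_*\le\|u_0\|_{L^2}^2/E_2(0)$. For a perturbation of size $\delta$ of a shear flow we have $E_i(0)=O(\delta^2)$, so these bounds are at best of order $\delta^{-2}$. As noted in [5, §6], the theorem does not say which alternative in (1.2) occurs.

The singularity results [6, 8, 9, 15] concern flows in which $u$ is constant on a vertical segment. Such flows violate the Rayleigh condition.

### New results

**Theorem 1.** *Every Rayleigh solution on $[0,T]$ with $\varepsilon>0$ satisfies*
$$T\le\frac{80}{\varepsilon}\sqrt{\log\frac M\varepsilon}.$$
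*In particular, for $H^4$ data with $\min\partial_y\omega_0>0$, we have $T_*=\infty$ if and only if the datum is a shear flow.*

There is no sign condition and no condition at the walls. The bound involves no derivative of the vorticity. By the symmetry $(x,t,w)\mapsto(-x,-t,-w)$, it also holds backward in time.

Let $\mathcal M$ be the set of $\omega_0\in H^4(D)$ such that
$$\min\partial_y\omega_0>0,\qquad \omega_0(\cdot,0)\equiv a_-,\qquad \omega_0(\cdot,1)\equiv a_+$$
for constants with $a_-a_+>0$. These are the data in Brenier's class with monotone velocity profile.

**Theorem 2.** *Let $\omega_0\in\mathcal M$. If $T\le T_*$ is finite and $\inf_{D\times[0,T)}\omega_y>0$, then $\sup_{t<T}\|\omega(t)\|_{H^4}<\infty$. Consequently, every non-shear datum in $\mathcal M$ satisfies*
$$T_*<\infty\qquad\text{and}\qquad\liminf_{t\uparrow T_*}\ \min_D\omega_y(t)=0.$$

**Theorem 3.** *Let $\Omega=\Omega(y)\in\mathcal M$. Let $f\in H^4(D)$ vanish on the walls, with $f_x\not\equiv0$. There are $c,C>0$ such that, for $\omega_0=\Omega+\delta f$ and all small $\delta>0$,*
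$$\frac{c}{\delta\log(1/\delta)}\le T_*\le\frac C\delta .$$

**Proposition 4.** *For $0<\delta\le1$ there is a real-analytic solution of (1.1) on $D\times\mathbb R$ that satisfies the Rayleigh condition exactly when $|t|<4/(\pi\delta)$. For these solutions, $\varepsilon/\delta$ has a finite positive limit as $\delta\to0$.*

Thus the power $\varepsilon^{-1}$ in Theorem 1 is optimal, and breakdown cannot in general be strengthened to singularity formation. We do not know whether the logarithms are necessary, or whether Theorem 2 holds outside $\mathcal M$.

### Method and credit

We use Brenier's semi-Lagrangian variables. In them, the velocity on each vorticity level solves the same forced Burgers equation. For Theorem 1, we embed each of these solutions in an ordered family that fills phase space, and we show that this forces its oscillation to be small. A conserved quantity of Arnold's energy–Casimir type prevents that.

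Shock formation for foliations by forced Burgers solutions was studied by Bialy [2], using Hopf's method. Our estimate uses instead an interaction functional in the spirit of Tartar and Bony. Lemma 2.3 is a form of the Lasry–Lions identity [10].

For Theorem 2, we use a Riemann invariant of the kind introduced by Teshukov for Benney's equations [14]; see also [7]. We combine it with a Hardy-space estimate and a logarithmic Gronwall argument as in Beale–Kato–Majda [1].

## 2. Leaves and a conserved quantity

In Sections 2 and 3 we fix a Rayleigh solution on $[0,T]$. The symbol $\|\cdot\|$ denotes the norm of $L^2(\mathbb T)$.

### 2.1. Leaves

A *leaf* is a Lipschitz function $z$ on $\mathbb T\times[0,T]$ such that
$$z_t+zz_x+P_x=0\quad\text{a.e.}$$
The maximum of two leaves $z_1,z_2$ is a leaf, because its gradient equals that of $z_i$ almost everywhere on the set where it equals $z_i$.

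The mean $c=\bar z$ of a leaf is constant in time. Write $e=z-c$, and define $\phi$ by $\phi_x=e$, $\bar\phi=0$. Then
$$\phi_t+ce+\tfrac12e^2+P=\tfrac12\|e\|^2. \tag{2.1}$$
We will use that every periodic function $\phi$ of mean zero satisfies
$$\|\phi\|_{L^\infty}\le\tfrac12\|\phi_x\|_{L^1}. \tag{2.2}$$

For $a\in\mathbb R$, let $h(x,t,a)$ be the unique minimizer of $y\mapsto u(x,y,t)-ay$ on $[0,1]$. Thus $\omega(x,h,t)=a$ when this equation has a solution, and otherwise $h\in\{0,1\}$. Since $\omega$ is Lipschitz and $\min\omega_y>0$, the function $h$ is Lipschitz. It equals $0$ for $a\le-M$ and $1$ for $a\ge M$. Put
$$v=u(x,h,t),\qquad \rho=h_a\ge0.$$
Then
$$v_a=a\rho,\qquad\int_{\mathbb R}\rho\,da=1.$$

For each $a$,
$$h_t+vh_x=w(x,h,t)\quad\text{a.e.} \tag{2.3}$$
On $\{0<h<1\}$ this is the vorticity equation. On $\{h=0\}\cup\{h=1\}$ both sides vanish almost everywhere. By (2.3) and the chain rule, each $v(\cdot,\cdot,a)$ is a leaf.

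Equation (2.3) can also be written $h_t+\partial_x\int_0^hu\,dy=0$. Differentiating in $a$ gives
$$\rho_t+(v\rho)_x=0 \tag{2.4}$$
in distributions. The averages $H(a)=\bar h$ and $V(a)=\bar v$ are independent of time, and they satisfy $H'=\bar\rho$ and $V'=aH'$. In the rest of this section $e=v-V$, so that
$$e_a=a(\rho-H').$$

### 2.2. The conserved quantity

Let $V_0=V(0)$. Since $v(x,t,0)=\min_yu$, we have $V\ge V_0$. Define
$$B=\int_D(u-V_0)^2-\int_{\mathbb R}(V-V_0)^2H'\,da,\qquad \nu(a)=\frac{V(a)-V_0}{a^2}\ge0.$$

**Lemma 2.1.** *The quantity $B$ is independent of time, $\int_{\mathbb R}\nu\,da=1$, and*
$$\varepsilon^2\le B=\iint e^2\,(\rho-H'+\nu)\,dx\,da. \tag{2.5}$$

*Proof.* Conservation follows from that of $\int_Du^2$ and $\int_Du$.

By the definition of $h$, we have $u(x,y,t)\ge v+a(y-h)$ for all $y\in[0,1]$. Take $y=H(a)$ and average in $x$. This gives $\bar u(H(a),t)\ge V(a)\ge V_0$. Hence
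$$\int_0^1(\bar u-V_0)^2dy=\int(\bar u(H(a),t)-V_0)^2H'\,da\ge\int(V-V_0)^2H'\,da.$$
Therefore $B\ge\int_D(u-\bar u)^2$. At $t=0$ this reads $B\ge\varepsilon^2$.

Next let
$$g(a)=\frac{V(a)-V_0}{a}=\frac1a\int_0^abH'(b)\,db.$$
This function is Lipschitz, tends to $0$ at $\pm\infty$, and satisfies $g'=H'-\nu$. So $\int\nu=\int H'=1$. Substituting $y=h$ and using $\bar e=0$, we find
$$B=\iint\big[e^2\rho+2(V-V_0)\,e\,(\rho-H')\big]=\iint\big[e^2\rho+g\,\partial_a(e^2)\big].$$
Integration by parts in $a$ gives (2.5). ∎

**Remark 2.2.** Brenier's necessary condition for global solvability, as recorded in [5, §1], is $\int_Du^2=\int V^2H'\,da$. So $B$ is the defect in that identity in the frame moving with speed $V_0$. Lemma 2.1 shows that in this frame the defect is positive for every non-shear flow. We do not use Brenier's condition, which concerns constant wall vorticity.

### 2.3. An averaged estimate

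Let $\chi(t)=\sqrt{2/T}\,\sin(\pi t/T)$, and put
$$\langle F\rangle=\int_0^TF\chi^2\,dt,\qquad\theta=\frac{2\pi}T.$$
Then $\langle1\rangle=1$. For Lipschitz $F$, integration by parts and the Cauchy–Schwarz inequality give
$$|\langle F'\rangle|\le\theta\,\langle F^2\rangle^{1/2}. \tag{2.6}$$

**Lemma 2.3.** *The function $N(t)=\iint e^2(\rho+H')\,dx\,da$ satisfies $\langle N\rangle\le4\theta^2$.*

*Proof.* Let $J=\iint\phi\rho\,dx\,da$, where $\phi$ is the mean-zero $x$-primitive of $e$. Since $\phi$ is Lipschitz, we may use it as a test function in (2.4). By (2.1),
$$J'=\iint\rho\,(\phi_t+ve)=\iint\rho\,\big(\tfrac12e^2+\tfrac12\|e\|^2-P\big)=\tfrac12N.$$
The pressure drops out because $\int\rho\,da=1$ and $\bar P=0$. By (2.2), $|J|\le\int\|e\|H'\,da\le N^{1/2}$. So (2.6) gives $\frac12\langle N\rangle\le\theta\langle N\rangle^{1/2}$. ∎

This does not yet bound $B$, because the weight $\nu$ is not dominated by $H'$. We need an estimate for each individual leaf.

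## 3. Proof of Theorem 1

**Lemma 3.1.** *For each $a$, the leaf $v(\cdot,\cdot,a)$ belongs to a family of leaves $(z^c)_{c\in\mathbb R}$ with the following properties.*

1. *The leaf $z^c$ has mean $c$.*
2. *The map $c\mapsto z^c$ is pointwise nondecreasing, and continuous in the uniform norm.*
3. *The functions $e^c=z^c-c$ satisfy $\int_{\mathbb R}\|e^c(t)\|^2dc\le4M^3$ for all $t$.*

*Proof.* Let $u_{\min}(x,t)$ and $u_{\max}(x,t)$ be the extrema of $u$ in $y$. Suppressing $(x,t)$, we have $u_{\min}=v(0)$. By convexity, $u_{\max}=\max\{v(M),v(-M)\}$. Since $v_a=a\rho$, the two paths of leaves
$$v(sa)\quad(0\le s\le1),\qquad\max\{v(a),v(s),v(-s)\}\quad(0\le s\le M)$$
are nondecreasing. They join $u_{\min}$ to $v(a)$, and $v(a)$ to $u_{\max}$.

For $p\notin[u_{\min},u_{\max}]$ put
$$G(x,t,p)=\int_0^1\frac{dy}{p-u}.$$
For smooth $F$, (1.1) gives $\partial_t\int F(u)\,dy+\partial_x\int uF(u)\,dy=-P_x\int F'(u)\,dy$. Taking $F(u)=1/(p-u)$ yields
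$$G_t+pG_x=P_xG_p. \tag{3.1}$$

We have $G_p<0$. Since $u$ is Lipschitz in $y$, the function $G$ decreases from $+\infty$ to $0$ on $(u_{\max},\infty)$. So for $\sigma>0$ the equation $G=1/\sigma$ has a unique solution $p^\sigma(x,t)>u_{\max}$. This solution is $C^1$ and increasing in $\sigma$. By (3.1) and implicit differentiation, it is a leaf.

The inequality $G\le1/(p-u_{\max})$ gives $p^\sigma\le u_{\max}+\sigma$. Hence $p^\sigma\to u_{\max}$ uniformly as $\sigma\downarrow0$. Also, since $\int u\,dy=0$,
$$pG=1+\frac1p\int_0^1\frac{u^2}{p-u}\,dy.$$
Together with $|u|\le M/2$, these facts give
$$0\le p^\sigma-\sigma\le\min\Big\{\frac M2,\frac{M^2}{4\sigma}\Big\}. \tag{3.2}$$
The same construction with $\sigma<0$ fills the region below $u_{\min}$.

Concatenating the four paths gives a continuous nondecreasing path of leaves whose means cover $\mathbb R$. Ordered leaves with the same mean coincide, so we may parametrize the path by its mean. The new parametrization is continuous by compactness.

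Finally, $|e^c|\le M$ for all $c$. By (3.2), $|e^c|\le M^2/|c|$ for $|c|\ge M$. This proves property 3. ∎

**Proposition 3.2.** *For such a family, $\psi(c)=\langle\|e^c\|^2\rangle$ satisfies*
$$\sup_c\psi(c)\le\theta^2\Big(9+6\log\big(1+4M^3/\theta^3\big)\Big).$$

*Proof.* Define the pseudometric
$$\gamma(r,s)=\big\langle\|e^s-e^r\|_{L^1}^2\big\rangle^{1/2}.$$
Since the leaves are ordered, $\|e^s-e^r\|_{L^1}\le2|s-r|$. Hence $\gamma(r,s)\le2|s-r|$.

**Step 1: approximate convexity.** We claim that, for $r<s$ and $\ell=s-r$,
$$\Delta(r,s):=\frac{\psi(r)+\psi(s)}2-\frac1\ell\int_r^s\psi\ \ge\ \frac13\gamma(r,s)^2-\frac\theta\ell\int_r^s\gamma(r,c)\,dc. \tag{3.3}$$

Let $\phi^c$ be the mean-zero primitive of $e^c$. Put
$$K(r,s)=\int\phi^re^s\,dx,\qquad d=e^s-e^r,\qquad F(c)=\int\Big(\frac{(e^c)^3}6-Pe^c\Big)dx.$$
By (2.1),
$$\partial_tK(r,s)=\int(\phi^r_te^s-e^r\phi^s_t)\,dx=\ell\int e^re^s\,dx-\frac16\int d^3\,dx+F(s)-F(r). \tag{3.4}$$

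Take a partition $r=c_0<\dots<c_n=s$. Write $\ell_j=c_j-c_{j-1}$ and $d_j=e^{c_j}-e^{c_{j-1}}$, and set
$$\Psi=K(r,s)-\sum_jK(c_{j-1},c_j).$$
A periodic function is orthogonal to its derivative. Hence $K(r,s)=\int\phi^rd\,dx$ and $K(c_{j-1},c_j)=\int\phi^{c_j}d_j\,dx$, so
$$\Psi=\sum_j\int(\phi^r-\phi^{c_j})\,d_j\,dx.$$
By (2.2) and $\|d_j\|_{L^1}\le2\ell_j$, we get $\langle\Psi^2\rangle^{1/2}\le\sum_j\ell_j\gamma(r,c_j)$. Then (2.6) gives
$$\langle\Psi'\rangle\ge-\theta\sum_j\ell_j\,\gamma(r,c_j). \tag{3.5}$$

Now compute $\Psi'$ from (3.4). The terms $F$, which contain the pressure, cancel. Let the mesh tend to zero. Since $\sum_j\int|d_j|^3\le2\ell\max_j\|d_j\|_{L^\infty}^2\to0$, we obtain, uniformly in $t$,
$$\Psi'\longrightarrow\ell\int e^re^s\,dx-\frac16\int d^3\,dx-\int_r^s\|e^c\|^2dc.$$
The ordering gives $d\ge-\ell$, so $-d^3\le\ell d^2$. Also $2e^re^s=(e^r)^2+(e^s)^2-d^2$. Hence the limit is at most
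$$\frac\ell2\big(\|e^r\|^2+\|e^s\|^2\big)-\frac\ell3\|d\|^2-\int_r^s\|e^c\|^2dc.$$
Average in time, and use (3.5) and $\|d\|\ge\|d\|_{L^1}$. This proves (3.3).

**Step 2: integration over scales.** The rest of the proof uses only (3.3), the stated properties of $\gamma$, the continuity of $\psi\ge0$, and $\int\psi\le4M^3$. These are invariant under translation of $c$, so it suffices to bound $\psi(0)$.

Fix $\ell_*\ge\theta$. On the triangle $\{r<0<s,\ s-r<\ell_*\}$ use the measure $dm=(s-r)^{-2}dr\,ds$. Its image under $(r,s)\mapsto\ell=s-r$ is $d\ell/\ell$. In particular, $\gamma$ and $\gamma^2$ are $m$-integrable.

Let
$$\beta(\ell)=\ell^{-2}\int(\ell-|c|)_+\,\psi(c)\,dc.$$
Then $\beta(0+)=\psi(0)$ and $\beta(\ell)\le4M^3/\ell$. Moreover,
$$\ell^{-2}\int_0^\ell\Delta(s-\ell,s)\,ds=\frac1{2\ell^2}\int_{-\ell}^\ell\psi-\frac{\beta(\ell)}\ell=\frac12\beta'(\ell).$$
So the $m$-integral of the left side of (3.3), taken as an improper integral at $\ell=0$, equals $\frac12(\beta(\ell_*)-\psi(0))$.

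On the right side, use $\gamma(r,c)\le\gamma(r,s)+\gamma(c,s)$ for $c<0$. This gives
$$\frac1\ell\int_r^s\gamma(r,c)\,dc\le\gamma(r,s)+\frac1\ell\int_r^0\gamma(c,s)\,dc+\frac1\ell\int_0^s\gamma(r,c)\,dc.$$
The last term has $m$-integral at most $\frac12\int\gamma\,dm$, by Fubini's theorem and $\int_c^\infty(s-r)^{-3}ds=\frac12(c-r)^{-2}$. By symmetry, so does the middle term. Therefore
$$\frac{\beta(\ell_*)-\psi(0)}2\ge\int\Big(\frac{\gamma^2}3-2\theta\gamma\Big)dm\ge-\int_0^{\ell_*}\min\{3\theta^2,4\theta\ell\}\,\frac{d\ell}\ell\ge-\theta^2\Big(4+3\log\frac{\ell_*}\theta\Big).$$
Choose $\ell_*=\theta+4M^3/\theta^2$. Then $\beta(\ell_*)\le\theta^2$, and the proposition follows. ∎

**Proof of Theorem 1.** Average (2.5) in time. The weight $\nu$ is a probability density, so Lemmas 2.3 and 3.1 and Proposition 3.2 give
$$\varepsilon^2\le\langle N\rangle+\sup_a\big\langle\|v(a)-V(a)\|^2\big\rangle\le\theta^2\Big(13+6\log\big(1+4M^3/\theta^3\big)\Big).$$
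Put $\tau=\varepsilon/\theta$ and $L=\log(M/\varepsilon)\ge\log2$. If $\tau\ge1$, then
$$\tau^2\le13+6\log5+18\log\tau+18L.$$
Since $18\log\tau\le\frac12\tau^2+9\log18-9$, it follows that $\tau^2\le80+36L\le152L$. This bound is trivially true if $\tau<1$. Hence $T=2\pi\tau/\varepsilon\le80\sqrt L/\varepsilon$.

Shear flows are stationary, which gives the last assertion. ∎

## 4. Proofs of Theorems 2 and 3

Let $\omega_0\in\mathcal M$. After the reflection $y\mapsto1-y$ if necessary, we may assume $0<a_-<a_+$. The wall values of $\omega$ are preserved by the flow. Until the last part of this section, $a$ ranges over $I=[a_-,a_+]$. The maps $(x,y)\mapsto(x,\omega)$ and $(x,a)\mapsto(x,h)$ are inverse diffeomorphisms between $D$ and $\mathbb T\times I$, and $\rho=1/\omega_y(x,h,t)$.

We use two standard facts.

* The $H^4$ norm of the inverse of such a diffeomorphism is bounded in terms of its own $H^4$ norm and a positive lower bound for its Jacobian. The same holds for the norm of the composition operator on $H^j$, $j\le4$. See [3].
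* For multi-indices with $|\alpha|+|\beta|=j$, Moser's inequality [13, Ch. 13] states that
$$\|\partial^\alpha f_1\,\partial^\beta f_2\|_{L^2}\le C\big(\|f_1\|_{L^\infty}\|f_2\|_{H^j}+\|f_1\|_{H^j}\|f_2\|_{L^\infty}\big). \tag{4.1}$$
On $\mathbb T$, the $H^j$ norms may be replaced by $\|\partial_x^j\cdot\|_{L^2}$.

Integrating $v_a=a\rho$ from the value $u(x,0,t)=-\int_0^1(1-y)\omega\,dy$ gives
$$v(a)=ah(a)-\int_{a_-}^ah\,db-\frac{a_-}2-\frac12\int_I(1-h)^2db. \tag{4.2}$$
Next, solve $-w_{yy}=\omega_x$ with the Dirichlet Green function. Under the substitution $y=h(b)$ we have $\omega_x\,dy=-h_x\,db$. Then (2.3) becomes
$$h_t(a)+v(a)h_x(a)+\int_I\Gamma(a,b)h_x(b)\,db=0,\qquad\Gamma(a,b)=h(a\wedge b)\big(1-h(a\vee b)\big). \tag{4.3}$$

On compact subintervals of $[0,T_*)$, the functions $h,v$ are therefore bounded in $H^4(\mathbb T\times I)$, and $h_t,v_t$ are bounded in $H^3$. By interpolation and (4.2)–(4.3), $h,v\in C_tC^2$ and $h_t,v_t\in C_tC^1$.

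Put
$$k=v_x,\qquad\kappa(t)=\|k(t)\|_{L^\infty},\qquad\Lambda(t)=\int_0^t\kappa,\qquad\eta=\|h_x(0)\|_{H^3(\mathbb T\times I)}.$$
By (2.4),
$$\exp(-\Lambda)\min\rho_0\le\rho\le\exp(\Lambda)\max\rho_0. \tag{4.4}$$

### 4.1. A Riemann invariant

Define a signed measure on $I$, with atoms at the endpoints, by
$$d\mu=\frac{db}{b^2}+\frac{\delta_{a_+}}{a_+}-\frac{\delta_{a_-}}{a_-}.$$
It satisfies $\int F\,d\mu=\int_IF'(b)\,b^{-1}db$. Since $v_a=a\rho$, $\int\rho\,da=1$ and $\int v\rho\,da=0$, we have $\int v\,d\mu=1$ and $\int v^2d\mu=0$. Differentiating these in $x$, we obtain
$$\int d\mu=0,\qquad\int v\,d\mu=1,\qquad\int k\,d\mu=\int vk\,d\mu=0. \tag{4.5}$$
For $a_-<a<a_+$, set
$$S(x,t,a)=\int\frac{k(b)-k(a)}{v(b)-v(a)}\,d\mu(b).$$

**Lemma 4.1.** *The ratio $S/\rho$ is constant along the curves $\dot x=v(x,t,a)$.*

*Proof.* Let $R=\int\log|v(b)-v(a)|\,d\mu(b)$. Since $v_a>0$ and $v_{xa},v_{ta}$ are continuous, the $x$- and $t$-derivatives of the integrand are bounded and continuous. So $R$ is $C^1$ in $(x,t)$, and $R_x=S$.

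The leaf equation gives
$$(\partial_t+v(a)\partial_x)\big(v(b)-v(a)\big)=-k(b)\big(v(b)-v(a)\big).$$
Hence $R_t+v(a)R_x=-\int k\,d\mu=0$. Let $\mathcal X(t,\xi)$ be the flow of $v(\cdot,\cdot,a)$. Differentiating $R(\mathcal X,t)=R(\xi,0)$ in $\xi$ shows that $S\,\mathcal X_\xi$ is constant along the flow. By (2.4), so is $\rho\,\mathcal X_\xi$. ∎

### 4.2. Recovering $k$ from $S$

The next estimate has a constant that does not depend on the regularity of the profile.

**Lemma 4.2.** *Fix $(x,t)$, and let $A=\pi^{-1}\sup_aa^3\rho|S|$. For every $r\ge2$,*
$$\Big(\int_I|k|^r\,a\rho\,da\Big)^{1/r}\le2rA\,a_+^{1/r}.$$

*Proof.* Let $v_\pm=v(a_\pm)$. For $p\in\mathbb C\setminus[v_-,v_+]$ put
$$\Phi(p)=\int\frac{d\mu}{v-p},\qquad q(p)=\frac1{\Phi(p)}\int\frac{k\,d\mu}{v-p}.$$
By (4.5), $d\lambda=(v-v_-)\,d\mu$ is a probability measure with $\int k\,d\lambda=0$. Again by (4.5),
$$(p-v_-)\Phi(p)=\int\frac{d\lambda}{v-p},\qquad(p-v_-)\int\frac{k\,d\mu}{v-p}=\int\frac{k\,d\lambda}{v-p}.$$
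The first identity shows that $\Phi$ has no zero off $[v_-,v_+]$. So $q$ is holomorphic there, and it is real on $\mathbb R\setminus[v_-,v_+]$. The two identities also give $q=O(1/|p|)$ at infinity.

We next show that $q$ is bounded in the upper half-plane $\mathbb C_+$. In the variable $s=v(b)$, the measure $\mu$ consists of two nonzero atoms at $v_\pm$ and the positive Lipschitz density $1/(b^3\rho)$. Hence, for $a_-<a<a_+$,
$$\operatorname{Im}\Phi(p)\to\frac\pi{a^3\rho(a)}\qquad\text{as }p\to v(a)\text{ in }\mathbb C_+. \tag{4.6}$$
Also $|\Phi(p)|\to\infty$ as $p\to v_\pm$, because the pole dominates the logarithmic contribution of the density. Thus $1/\Phi$ is bounded on bounded subsets of $\mathbb C_+$.

For any $a\in I$,
$$q(p)-k(a)=\frac1{\Phi(p)}\int\frac{k(b)-k(a)}{v(b)-p}\,d\mu(b). \tag{4.7}$$
Choose $a$ so that $v(a)$ is the point of $[v_-,v_+]$ nearest to $p$. Then $|v(b)-p|\ge|v(b)-v(a)|$, so the integrand is uniformly bounded. It follows that $(1+|p|)\,q(p)$ is bounded in $\mathbb C_+$. In particular, $q$ belongs to the Hardy space $H^2(\mathbb C_+)$.

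Now let $p\to v(a)$ vertically in (4.7). The integral tends to $S(a)$ by dominated convergence. By (4.6), the boundary values of $q$ satisfy
$$|q(v(a))-k(a)|\le A\quad\text{for a.e. }a.$$
Since $k$ is real, $|\operatorname{Im}q|\le A\,\mathbf 1_{[v_-,v_+]}$ almost everywhere on $\mathbb R$.

Up to sign, $\operatorname{Re}q$ is the Hilbert transform of $\operatorname{Im}q$. For $r\ge2$, the norm of the Hilbert transform on $L^r(\mathbb R)$ is $\cot\frac\pi{2r}\le r$ [12]. So the norm of $k$ in $L^r([v_-,v_+],ds)$ is at most $(r+1)A(v_+-v_-)^{1/r}$. Finally, $ds=a\rho\,da$ and $v_+-v_-\le a_+$. ∎

### 4.3. Closing the estimates

**Proposition 4.3.** *Suppose $\rho\le\rho^*$ for $0\le t<T$, where $T\le T_*$. Then, for $t<T$,*
$$\kappa(t)\le C\eta\,\big(1+\Lambda(t)+\log(1+t)\big), \tag{4.8}$$
*where $C$ depends only on $a_\pm$, $\rho^*$ and a positive lower bound for $\rho_0$.*

*Proof.* Let $X=\|\partial_x^4h\|_{L^2(\mathbb T\times I)}$ and $Z=\|\partial_x^3\rho\|_{L^2(\mathbb T\times I)}$. Then $X(0),Z(0)\le\eta$.

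Integrating $h_a=v_a/a$ by parts gives
$$h(a)=\frac{v(a)}a-\frac{v(a_-)}{a_-}+\int_{a_-}^a\frac{v(b)}{b^2}\,db.$$
Hence $|h_x|+|\Gamma_x|\le C\kappa$. By (4.1), (4.2) and $0\le h\le1$,
$$\|\partial_x^4v\|_{L^2(\mathbb T\times I)}\le CX,\qquad\|\partial_x^4\Gamma(a,b)\|\le C\big(\|\partial_x^4h(a)\|+\|\partial_x^4h(b)\|\big).$$

Write (4.3) as $h_t+\mathcal Lh_x=0$. The operator $\mathcal L(x,t)$ is symmetric on $L^2(I)$, and $\mathcal L_x$ has operator norm at most $C\kappa$. The commutator $[\partial_x^4,\mathcal L]h_x$ is a linear combination of the terms
$$\partial_x^iv_x\;\partial_x^{3-i}h_x,\qquad\int_I\partial_x^i\Gamma_x(a,b)\;\partial_x^{3-i}h_x(b)\,db\qquad(0\le i\le3).$$
Applying (4.1) in $x$ for fixed $a,b$ bounds its $L^2$ norm by $C\kappa X$. In the same way,
$$\|\partial_x^4(v\rho)-v\,\partial_x^4\rho\|_{L^2(\mathbb T\times I)}\le C(\kappa Z+\rho^*X).$$
The energy estimates for (4.3) and (2.4) are therefore
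$$X'\le C\kappa X,\qquad Z'\le C\kappa Z+CX.$$
They are justified by Friedrichs mollification in $x$. There are no boundary terms, since we integrate by parts only in $x$. Thus, for some $C_1\ge1$,
$$X+Z\le C\eta(1+t)\exp(C_1\Lambda). \tag{4.9}$$

Since $k_a=a\rho_x$, at time zero we have $|S|\le C\|\partial_x\rho_0\|_{L^\infty}\le C\eta$. By Lemma 4.1 and $\rho\le\rho^*$, the constant in Lemma 4.2 satisfies $A\le C\eta$ for all $x$ and all $t<T$.

The Sobolev and Poincaré inequalities in $x$ give $\sup_x\|k_a\|_{L^2(I)}\le CZ$. Hence $|k(a)-k(b)|\le CZ|a-b|^{1/2}$. Compare $k(a)$ with its average over a subinterval of $I$ of length $|I|\exp(-r)$ containing $a$. Lemma 4.2 and Hölder's inequality give, for every $r\ge2$,
$$\kappa\le CZ\exp(-r/2)+C\eta\,r\,(\min\rho)^{-1/r}.$$
Take $r=2+2C_1\Lambda+2\log(1+t)$. By (4.9), the first term is at most $C\eta$. By (4.4), $(\min\rho)^{-1/r}\le C$. This proves (4.8). ∎

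**Proof of Theorem 2.** The hypothesis says that $\rho$ is bounded above on $[0,T)$. Since $\Lambda'=\kappa$, (4.8) and Gronwall's lemma bound $\Lambda$ and $\kappa$ on $[0,T)$. Then (4.9) bounds $X$, and (4.4) bounds $\rho$ away from zero.

It remains to bound $W=\|\rho\|_{H^3(\mathbb T\times I)}$. Since $v_a=a\rho$, the gradient $\nabla_{x,a}v$ is bounded, and $\|v\|_{H^4}\le C(1+X+W)$. For $|\alpha|\le3$, inequality (4.1) on $\mathbb T\times I$ gives
$$\|\partial^\alpha\partial_x(v\rho)-v\,\partial_x\partial^\alpha\rho\|_{L^2}\le C\big(\|\nabla v\|_{L^\infty}W+\|v\|_{H^4}\|\rho\|_{L^\infty}\big)\le C(1+W).$$
The energy estimate for (2.4) now gives $W'\le C(1+W)$. So $W$ is bounded, and hence so is $\|h\|_{H^4}$. Inverting the diffeomorphism bounds $\|\omega\|_{H^4}$.

For non-shear data, $T_*<\infty$ by Theorem 1. If $\omega_y$ stayed bounded away from zero on $[0,T_*)$, both alternatives in (1.2) would fail. ∎

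**Proof of Theorem 3.** For small $\delta$, the data lie in $\mathcal M$, and $\rho_0$ is bounded above and away from zero uniformly in $\delta$.

*Lower bound.* Since $h_x=-(\omega_x/\omega_y)(x,h)$, we have $\eta\le C\delta$. As long as $\Lambda\le1$, (4.4) gives $\rho\le3\max\rho_0$. Then (4.8) gives
$$\Lambda(t)\le C\delta\,t\log(2+t).$$
If $c$ is small, the right side is at most $1/2$ for $t\le t_\delta:=c/(\delta\log(1/\delta))$. By continuity, $\Lambda\le1/2$ and $\rho\le3\max\rho_0$ on $[0,\min\{t_\delta,T_*\})$. Theorem 2 now implies $T_*>t_\delta$.

*Upper bound.* We return to the notation of Section 2, with $a\in\mathbb R$, $e=v-V$, and any $T<T_*$. In the present case:

* $\rho=H'=0$ outside $I$;
* $\nu=0$ for $a\le a_-$;
* $\nu\le a_+/a_-^2\le CH'$ on $I$;
* $e(a)=e(a_+)$ for $a\ge a_+$.

Moreover,
$$\nu_+:=\int_{a_+}^\infty\nu\,da=\frac{V(a_+)-V_0}{a_+}\ge\frac{a_-}{a_+}.$$
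With $g$ as in the proof of Lemma 2.1,
$$\int(V-V_0)(\rho-H')\,da=\int g\,e_a\,da=\int e\,(\nu-H')\,da.$$
The constraint $\int(v-V_0)\rho\,da=-V_0$ therefore shows that
$$\nu_+e(a_+)+\int_Ie\,(\rho-H'+\nu)\,da$$
is independent of $x$. Since $e(a_+)$ has mean zero, the Cauchy–Schwarz inequality gives
$$\nu_+\|e(a_+)\|\le\Big\|\int_Ie\,(\rho-H'+\nu)\,da\Big\|\le CN^{1/2}.$$
By (2.5), $\varepsilon^2\le B\le CN(t)$ for all $t$. Lemma 2.3 then gives $T\le C/\varepsilon$. Finally, $u_0-\bar u_0$ depends linearly on $\delta$ and is nonzero, so $\varepsilon$ is a fixed positive multiple of $\delta$. ∎

## 5. Proof of Proposition 4

For $|s|\le\frac12$ let $U(s)=\frac{s^2}2-\frac1{24}$ and $\vartheta(x,s,t)=2\pi(x-U(s)t)$. Define
$$Y(x,s,t)=\int_{-1/2}^s\big(1+\delta\sigma\sin\vartheta(x,\sigma,t)\big)\,d\sigma.$$
Then $Y_s\ge\frac12$. Also $Y(x,\frac12,t)=1$, because $U$ is even. So $s\mapsto Y$ is an analytic diffeomorphism onto $[0,1]$ for every $(x,t)$. At the point $y=Y(x,s,t)$ set
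$$u=U(s),\qquad w=Y_t+UY_x,\qquad P=0.$$

Then $w$ vanishes on the walls. The label $s$ is constant along particle paths, so $u_t+uu_x+wu_y=0$. Moreover,
$$u_x+w_y=\frac{Y_{st}+UY_{sx}}{Y_s}=0.$$
Thus we have a global analytic solution of (1.1). Its flux is $\int UY_s\,ds=0$.

Its vorticity is $\omega=s/Y_s$, and
$$\omega_y=\frac{Y_s-sY_{ss}}{Y_s^3}=\frac{1+2\pi\delta\,t\,s^3\cos\vartheta}{(1+\delta s\sin\vartheta)^3}.$$
The minimum of the numerator over $(x,s)$ is $1-\pi\delta|t|/4$. So the Rayleigh condition holds exactly for $|t|<4/(\pi\delta)$.

At $t=0$, put $\zeta=y-\frac12$. Then $\zeta=s+\frac\delta2(s^2-\frac14)\sin2\pi x$, and hence
$$u_0=U(\zeta)+\frac\delta2\,\zeta\Big(\frac14-\zeta^2\Big)\sin2\pi x+O(\delta^2).$$
Therefore $\varepsilon/\delta$ has a finite positive limit. ∎

## References

1. J. T. Beale, T. Kato, A. Majda, *Remarks on the breakdown of smooth solutions for the 3-D Euler equations*, Comm. Math. Phys. 94 (1984).
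2. M. Bialy, *On shocks formation in forced Burgers equation and application to a quasi-linear system*, Geom. Funct. Anal. 10 (2000); arXiv:math/9902138.
3. J.-P. Bourguignon, H. Brezis, *Remarks on the Euler equation*, J. Funct. Anal. 15 (1974).
4. Y. Brenier, *Homogeneous hydrostatic flows with convex velocity profiles*, Nonlinearity 12 (1999), 495–512.
5. V. Cañulef-Aguilar, *On the collapse of the local Rayleigh condition for the hydrostatic Euler equations and the finite time blow-up for the semi-Lagrangian equations*, arXiv:2112.14219.
6. C. Cao, S. Ibrahim, K. Nakanishi, E. S. Titi, *Finite-time blowup for the inviscid primitive equations of oceanic and atmospheric dynamics*, Comm. Math. Phys. 337 (2015).
7. A. A. Chesnokov, G. A. El, S. L. Gavrilyuk, M. V. Pavlov, *Stability of shear shallow water flows with free surface*, arXiv:1610.04331.
8. C. Collot, S. Ibrahim, Q. Lin, *Stable singularity formation for the inviscid primitive equations*, Ann. Inst. H. Poincaré C, doi:10.4171/AIHPC/87.
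9. C. Collot, S. Ibrahim, L. Qian, *Near-blowup asymptotic analysis and analytical extension for the inviscid primitive equations*, arXiv:2610.28403.
10. J.-M. Lasry, P.-L. Lions, *Mean field games*, Jpn. J. Math. 2 (2007).
11. N. Masmoudi, T. K. Wong, *On the $H^s$ theory of hydrostatic Euler equations*, Arch. Ration. Mech. Anal. 204 (2012).
12. S. K. Pichorides, *On the best values of the constants in the theorems of M. Riesz, Zygmund and Kolmogorov*, Studia Math. 44 (1972).
13. M. E. Taylor, *Partial Differential Equations III: Nonlinear Equations*, Springer.
14. V. M. Teshukov, *On hyperbolicity of long-wave equations*, Soviet Math. Dokl. 32 (1985).
15. T. K. Wong, *Blowup of solutions of the hydrostatic Euler equations*, Proc. Amer. Math. Soc. 143 (2015), 1119–1125.
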